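# The optimal form of Lee's degeneration theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lee proved that for an alternating knot, the spectral sequence of her endomorphism of Khovanov homology has no differential after $d_1$. We determine exactly how this extends to arbitrary knots: the differential $d_r$ is nonzero for some knot within $a$ crossing changes of an alternating knot if and only if $2r\le a+2$. In particular, every $d_r$ is nonzero for some knot, which answers a question of Manolescu and Marengon. For every $n$ we construct a knot with torsion order $n$, unknotting number $n$ and alternation number $n-1$. We also show that over every field the torsion order takes every nonnegative value. No computer calculation is used.

## 1. Introduction

Lee [Lee] defined an endomorphism $\Phi$ of rational Khovanov homology, of bidegree $(1,4)$. It is the first differential of a spectral sequence with $E_1=Kh(K;\mathbb Q)$ and $\dim E_\infty=2$, in which $d_r$ has bidegree $(1,4r)$ [Lee, Ra]. She proved that alternating knots have thin homology. Hence $d_r=0$ for $r\ge2$, and $\Phi$ pairs off all but two generators in "knight moves".

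The length of the spectral sequence is measured by the *torsion order* $\operatorname{ord}_{\mathbb F}(K)$. This is the least $m$ such that $h^m$ kills the torsion of the reduced Bar-Natan homology $\widetilde H(K)$, a module over $\mathbb F[h]$, where $\mathbb F$ is a field. If $\operatorname{char}\mathbb F\ne2$ and the torsion order is positive, then

$$\text{the last nonzero Lee differential is } d_r,\qquad r=\lceil \operatorname{ord}_{\mathbb F}(K)/2\rceil. \tag{1}$$

### Previous results

Let $u(K)$ be the unknotting number. Let $\operatorname{alt}(K)$ be the least number of crossing changes that make $K$ alternating.

* Manolescu and Ozsváth [MO] extended Lee's theorem to quasi-alternating links.
* Alishahi and Dowlin [AD, Al], and Caprau, González, Lee, Lowrance, Sazdanović and Zhang [C+], bounded the length of the spectral sequence by $u$ and by $\operatorname{alt}$, respectively. In terms of torsion order the bounds are
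$$\operatorname{ord}_{\mathbb F}(K)\le u(K),\qquad \operatorname{ord}_{\mathbb F}(K)\le \operatorname{alt}(K)+1. \tag{2}$$
* Manolescu and Marengon [MM] found, by computer, a knot with $d_2\neq0$ over $\mathbb Q$. They asked whether, for each $r\ge3$, some knot has $d_r\ne0$.
* Their knot has $\operatorname{ord}_{\mathbb Q}=3$. Schütz [Sc] computed a variant with $\operatorname{ord}_{\mathbb Q}=4$, and reported that the next case is out of computational range.

To my knowledge, no knot with $\operatorname{ord}_{\mathbb Q}>4$, equivalently with a nonzero rational differential beyond $d_2$, was known. Nor was the torsion order known to be unbounded over any field.

### New results

**Theorem A.** *For every $n\ge1$, the knot $K_n$ defined in Section 3 has the following properties.*

1. *$u(K_n)=n$ and $\operatorname{alt}(K_n)=n-1$.*
2. *If $\operatorname{char}\mathbb F$ is zero or greater than $n$, then $\widetilde H^{-1}(K_n)$ has a direct summand $\mathbb F[h]/(h^n)$, and $\operatorname{ord}_{\mathbb F}(K_n)=n$.*
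3. *If $\operatorname{char}\mathbb F=p>0$ and $m$ is a power of $p$ with $2m-1\le n$, then $\operatorname{ord}_{\mathbb F}(K_n)\ge m$.*

Thus over $\mathbb Q$ both bounds in (2) are attained simultaneously at every positive value.

**Theorem B.** *Work over $\mathbb Q$, and let $r\ge1$ and $a\ge0$.*

1. *There is a knot with $\operatorname{alt}(K)\le a$ and $d_r\ne0$ if and only if $2r\le a+2$.*
2. *There is a knot with $u(K)\le a$ and $d_r\neq0$ if and only if $2r\le a+1$.*

Lee's degeneration theorem for alternating knots is the case $a=0$ of part 1. The "only if" statements are the known bounds (2). The "if" statements are new for all $r\ge3$ and answer the question of [MM].

**Theorem C.** *Over every field, every nonnegative integer is the torsion order of some knot.*

These theorems concern the differentials themselves. We do not address which formal knight-move decompositions the Poincaré polynomial of $K_n$ admits.

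### Method

The complex of the torus link $T(2n,-2n)$ is a module over a ring $R$ of basepoint operators. We show that its lowest homology group, a cyclic module $R/I$, splits off in the derived category of $R$. Joining the components by highly twisted bands produces a knot whose homology contains a Tor group of $R/I$. That Tor group has large torsion for an elementary reason.

The use of a full twist on $2n$ strands is suggested by [MM, Sc]. The ring $R/I$ deforms the cohomology ring of the $(n,n)$ Springer variety. The presentation and monomial basis of that ring appear in [Kh2], and its relation to torus links in [St]. The principle that infinite twisting computes derived tensor products goes back to [Pr, Ro].

## 2. Conventions and quoted results

Let $A=\mathbb F[h][z]/(z^2-hz)$. It is a Frobenius algebra over $\mathbb F[h]$ with

$$\Delta(1)=1\otimes z+z\otimes1-h\,1\otimes1,\quad \Delta(z)=z\otimes z,\quad \varepsilon(1)=0,\quad\varepsilon(z)=1.$$

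Both $h$ and $z$ have quantum degree $-2$. In the module $A^{\otimes m}$ assigned to $m$ circles, the element $1$ has quantum degree $m$.

An oriented diagram $D$ has a bigraded cochain complex $C(D)$ with homology $H(D)$ [BN1, Kh3]. Setting $h=0$ gives Khovanov's complex. A point on an edge of $D$ gives a chain endomorphism, a *dot*, which multiplies by $z$ on the circle through that point. For a knot, $\widetilde H$ is the homology of $\widetilde C=C/zC$, formed using a basepoint.

We recall why (1) holds (see also [Sc]). Lee's complex, with differential $d+t\Phi$, is a complex over $\mathbb F[X]$ via a basepoint, where $X^2=t$. Substituting $X=z-h/2$ and $t=h^2/4$, and then setting $z=0$ at the basepoint, identifies it with $\widetilde C$, with $h=-2X$. Now $d_r\ne0$ exactly when its homology has an $\mathbb F[t]$-summand $\mathbb F[t]/(t^r)$. Finally,

$$\mathbb F[X]/(X^m)\cong \mathbb F[t]/(t^{\lceil m/2\rceil})\oplus\mathbb F[t]/(t^{\lfloor m/2\rfloor}).$$

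We use the following known facts.

**(F1) Locality** [BN1, BN2]. An oriented tangle diagram has a complex in the category of dotted cobordisms associated with $A$. This complex is compatible with planar gluing. Up to bigraded homotopy equivalence, it is invariant under isotopy rel boundary. For crossingless tangles $X,Y$ without closed components, $\operatorname{Hom}(X,Y)$ is a tensor product of copies of $A$, one for each circle of $X\cup\overline Y$.

**(F2) Lee's basis** [Lee, Ra, MTV]. Fix a checkerboard colouring of $D$. For an orientation $\mathfrak o$, label each circle of its oriented resolution by $z$ or $h-z$, according to the colour on its left. The resulting cycles $s_{\mathfrak o}$ give a basis of $H(D)[h^{-1}]$. The homological degree of $s_{\mathfrak o}$ is the number of negative crossings for $\mathfrak o$ minus the number for the given orientation.

**(F3) Torus links** [St, Section 3]. Take the positive torus link $T(2n,2n)$ and reverse $n$ components. Its integral Khovanov homology vanishes in positive homological degrees. In homological degree $0$ it is free of rank $\binom{2n}n$, and its part in quantum degree $-2n$ has rank one.

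**(F4) Crossing changes** [AD, Al; LMZ, Section 1]. If two knots differ by a crossing change, there are chain maps in both directions between their reduced complexes whose composites are homotopic to multiplication by $h$. Consequently their torsion orders differ by at most $1$.

Alternating knots are thin [Lee, MO], so they have torsion order at most $1$. Together with (F4), this gives (2).

## 3. The knots

Let $F=(\sigma_1\cdots\sigma_{2n-1})^{-2n}$ be the negative full twist on $2n$ strands. Let $L_n$ be its closure, with the strands oriented alternately up and down. This diagram has $2n^2$ positive crossings.

Just above $F$, the diagram consists of parallel vertical segments $\ell_1,\dots,\ell_{2n}$. For $1\le i<2n$, place a flat horizontal band between $\ell_i$ and $\ell_{i+1}$, at a height increasing with $i$.

We replace these bands by tangles with two ends on the left and two on the right, and compose such tangles horizontally. Write $\mathbf 1$ for two horizontal arcs and $e$ for two vertical arcs. Inserting $\mathbf 1$ performs the band surgery, while inserting $e$ leaves $L_n$ unchanged. The two edges of each band are oppositely oriented.

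Fix an even integer $s>0$ and define three tangles.

* $T^-$ is a horizontal twist region with $s$ negative crossings.
* $T^+$ is its inverse, with $s$ positive crossings.
* $G$ is obtained from $T^+$ by giving its two upper ends a full twist about each other. The handedness is chosen so that the two new crossings are positive. We call them the *clasp*.

The oriented resolution of $T^+$ is $e$ together with circles. That of the clasp is $\mathbf 1$ together with a circle. Hence **$G$ is a positive diagram whose oriented resolution is $\mathbf 1$ together with circles.**

Let $K(n,s)$ be obtained by inserting $T^-G$ in each odd-numbered band and $T^-$ in each even-numbered band. All these tangles connect their ends as $\mathbf 1$ does, so $K(n,s)$ is a knot. Put

$$K_n=K(n,\,2n^2+4).$$

**Lemma 1.** *$u(K(n,s))\le n$ and $\operatorname{alt}(K(n,s))\le n-1$.*

*Proof.* Change one crossing of the clasp in the first band. This turns $T^-G$ into $T^-T^+=\mathbf 1$.

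The first two components of $L_n$ cobound an annulus whose interior misses the other components and the other bands. The first band is now a rectangle across this annulus. Surgery on it therefore gives the boundary of a disk.

If $n=1$, the result is the unknot. If $n>1$, the disk is attached to the rest of the knot only by the second band. Retracting the disk and that band leaves $K(n-1,s)$.

So $n$ crossing changes give the unknot, and $n-1$ give $K(1,s)$. The latter is the union of the rational tangle $T^-G$ and a two-crossing twist region. It is therefore a two-bridge knot, and so is alternating. ∎

## 4. A complex built from crossingless matchings

Let

$$R=\mathbb F[h][z_1,\dots,z_{2n}]/(z_i^2-hz_i),\qquad \mathfrak m=(z_1,\dots,z_{2n}).$$

Put $y_i=z_i$ for odd $i$ and $y_i=h-z_i$ for even $i$. Define $g_j\in R$ and the ideal $I$ by

$$\sum_{j\ge0}g_j\xi^j=(1+h\xi)^{-n}\prod_{i=1}^{2n}(1+y_i\xi),\qquad I=(g_1,\dots,g_n). \tag{3}$$

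Setting every $z_i$ to zero shows that $I\subset\mathfrak m$. In this section we construct a complex whose only cohomology is $R/I$.

### 4.1. Disk cobordisms

Let $X,Y$ be crossingless tangles without closed components, with the same $2m$ endpoints. Put

$$\rho(X,Y)=m-\#\{\text{circles of }X\cup\overline Y\}.$$

Let $\delta_{XY}\colon X\to Y$ be the cobordism consisting of one undotted disk for each circle. It corresponds to $1$, and it spans the part of $\operatorname{Hom}(X,Y)$ of highest quantum degree.

The surface $\delta_{YZ}\delta_{XY}$ has no closed components. It has Euler characteristic $m-\rho(X,Y)-\rho(Y,Z)$ and has $m-\rho(X,Z)$ boundary circles. For a surface without closed components, the Euler characteristic is at most the number of boundary circles, with equality only for a union of disks. So $\rho$ satisfies the triangle inequality, and

$$\rho(X,Y)+\rho(Y,Z)=\rho(X,Z)\quad\Longrightarrow\quad\delta_{YZ}\delta_{XY}=\delta_{XZ}\ \text{ as surfaces}. \tag{4}$$

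### 4.2. The poset of matchings

Let $\mathcal M_n$ be the set of crossingless matchings of the points $1,\dots,2n$ on the boundary of a half-plane. For $i<2n$, *gap $i$* is the interval between $i$ and $i+1$. Gap $2n$ is the outer gap.

Each complementary region of a matching touches gaps of only one parity. A matching therefore determines an *odd partition* of the odd gaps and an *even partition* of the even gaps. The odd partition gives the standard bijection from $\mathcal M_n$ to the noncrossing partitions of an $n$-element set. The even partition is its Kreweras complement, and complementation reverses refinement [Kr].

Write $a\le b$ if the odd partition of $a$ refines that of $b$. Equivalently, the even partition of $b$ refines that of $a$. The least element is $o=(1\,2)(3\,4)\cdots$, and the greatest is $(2\,3)(4\,5)\cdots(1\ 2n)$.

These two matchings together form one circle, so their distance is $n-1$. Every maximal chain has $n-1$ steps. Each step merges two blocks of the odd partition, so it is a single saddle and has distance $1$. By the triangle inequality, $\rho$ is additive along chains.

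Thus (4) applies whenever $a\le b\le c$. Each component of $\delta_{bc}\delta_{ab}$ is then a disk, so

$$\text{both ends of each arc of }b\text{ lie on the same circle of }a\cup\overline c. \tag{5}$$

For a chain $\gamma=(a_0<\dots<a_k)$, let $\pi(\gamma)$ be the partition of $\{1,\dots,2n\}$ given by the circles of $a_0\cup\overline{a_k}$. By (5), it is the equivalence relation generated by the arcs of all the $a_j$. Put

$$R_\gamma=R/(z_i-z_j: i,j\text{ lie in the same block of }\pi(\gamma)).$$

If $\gamma\subset\gamma'$, there is a quotient map $R_\gamma\to R_{\gamma'}$. With the usual simplicial signs, these maps define a cochain complex $N$ with

$$N^k=\bigoplus_{\gamma=(a_0<\dots<a_k)}R_\gamma.$$

### 4.3. The cohomology of $N$

For $U\subset\{1,\dots,2n\}$, let $\Delta_U$ be the set of chains $\gamma$ such that every element of $U$ is the least element of its block in $\pi(\gamma)$. This set is closed under passing to subchains, so it is a simplicial complex.

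Call $U=\{i_1>i_2>\cdots\}$ *admissible* if $i_k\le 2n+1-2k$ for all $k$.

**Lemma 2.** *$\Delta_U$ is contractible if $U$ is admissible, and empty otherwise.*

*Proof.* We use induction on $n$, taking $\mathcal M_0$ to be a point. If $U=\emptyset$, then $\Delta_U$ is a cone with vertex $o$. Otherwise let $i=\max U$. If $i=2n$, then $U$ is not admissible, and $\Delta_U$ is empty because every block has at least two elements. So suppose $i<2n$.

Define $f\colon\mathcal M_n\to\mathcal M_n$ as follows. It fixes the matchings that contain the arc $(i,i+1)$. In any other matching, it replaces the arcs $(i,j)$ and $(i+1,l)$ by $(i,i+1)$ and $(j,l)$.

On the partition containing gap $i$, the map $f$ makes that gap a singleton and changes nothing else. Hence $f$ is idempotent and order preserving. Moreover $f\le\mathrm{id}$ if $i$ is odd, and $f\ge\mathrm{id}$ if $i$ is even.

Let $\gamma\in\Delta_U$, and let $\pi'$ be obtained from $\pi(\gamma)$ by merging the blocks of $i$ and $i+1$. We claim that each element of $U$ is still least in its block of $\pi'$. This is clear if the two blocks coincide. Suppose they differ. Since $i$ is the leftmost point at which its circle meets the axis, the circle through $i+1$ lies inside that circle. All points in the block of $i+1$ therefore exceed $i=\max U$, which proves the claim.

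Every arc of every matching in $\gamma\cup f(\gamma)$ has both ends in one block of $\pi'$. So every chain contained in $\gamma\cup f(\gamma)$ belongs to $\Delta_U$. Hence $f$ maps $\Delta_U$ to itself, and the standard prism homotopy between the comparable maps $f$ and $\mathrm{id}$ stays in $\Delta_U$.

It follows that $\Delta_U$ is homotopy equivalent to its subcomplex of chains all of whose members contain $(i,i+1)$. Deleting this arc identifies that subcomplex with $\Delta_{U\setminus\{i\}}$ for $\mathcal M_{n-1}$. Finally, since $i<2n$, the set $U$ is admissible for $n$ exactly when $U\setminus\{i\}$ is admissible for $n-1$. ∎

**Proposition 3.** *$H^k(N)=0$ for $k>0$, and the diagonal map $R\to N^0$ induces an isomorphism $R/I\cong H^0(N)$.*

*Proof.* Write $z_U=\prod_{i\in U}z_i$. Let $V\subset R$ be the free $\mathbb F[h]$-module spanned by the $z_U$ with $U$ admissible.

*Step 1: $V\to N$ is a quasi-isomorphism.* The space $R_\gamma/h$ has a basis consisting of the $z_U$ with $\gamma\in\Delta_U$. The map to $R_{\gamma'}/h$ sends $z_U$ to the basis element $z_U$ if $\gamma'\in\Delta_U$. Otherwise it sends $z_U$ to zero or to a basis monomial with smaller index sum.

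Filter $N/h$ by index sum. The associated graded complex is the direct sum, over $U$, of the simplicial cochain complexes of $\Delta_U$. The image of $z_U\in R$ has leading term the constant $0$-cochain $1$ on $\Delta_U$. By Lemma 2, $V/h\to N/h$ is a quasi-isomorphism.

Both $V$ and $N$ are finitely generated, graded and free over $\mathbb F[h]$. So $V\to N$ is a quasi-isomorphism by the graded Nakayama lemma.

*Step 2: $I$ maps to zero.* Each arc $(i,j)$ of a matching $a$ joins an odd point to an even point. In $R_a$ we therefore have $y_i+y_j=h$ and $y_iy_j=0$. Thus $\prod_i(1+y_i\xi)=(1+h\xi)^n$ in $R_a$.

*Step 3: $V\to R/I$ is onto.* It suffices to work modulo $h$. There we have $y_i=\pm z_i$, $y_i^2=0$, and $\prod_i(1+y_i\xi)\equiv1 \pmod{\xi^{n+1}}$.

Suppose $U$ is not admissible, and take the least $k$ with $i_k\ge2n+2-2k$. Then $k\le n$. The set $U'=\{i_1,\dots,i_k\}$ lies among the last $2k-1$ indices. Let $W$ consist of the other $k-1$ of these indices. Then

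$$\prod_{i\notin W}(1+y_i\xi)\equiv\prod_{i\in W}(1-y_i\xi)\pmod{\xi^{n+1}}.$$

The coefficient of $\xi^k$ on the right is zero. In the coefficient on the left, $\pm z_{U'}$ is the unique monomial of largest index sum. Multiplying by $z_{U\setminus U'}$ expresses $z_U$ in terms of monomials of smaller index sum. Induction on that sum proves surjectivity.

The composite $V\to R/I\to H^0(N)$ is an isomorphism and the first map is onto. So both maps are isomorphisms. ∎

## 5. Splitting the complex of the torus link

Put $C=C(L_n)$. It is a complex of $R$-modules, with $z_i$ acting by a dot on $\ell_i$.

**Theorem 4.** *In the derived category of $R$-modules, $R/I$, placed in degree $0$, is a direct summand of $C$.*

*Proof.* We construct $R$-linear chain maps $H^0(C)\to C\to E$ whose composite is a quasi-isomorphism, where the only homology of $E$ is $R/I$.

*Step 1: the lowest homology of $C$.* Cancel all invertible entries of the differential of $C$ over $\mathbb F[h]$. This gives a homotopy equivalent free complex whose generators have the bidegrees of $Kh(L_n;\mathbb F)$.

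By (F3), universal coefficients and mirror duality, this complex vanishes in negative degrees. Its degree-zero term has rank $\binom{2n}n$ and has a generator in quantum degree $2n$.

By (F2), an orientation with $j$ strands pointing up contributes to homological degree $2(n-j)^2$. So $H^0(C)[h^{-1}]$ has a basis indexed by the $\binom{2n}n$ *balanced* orientations, those with $j=n$. Comparing ranks shows that the differential out of degree zero in the simplified complex vanishes.

Hence $H^{<0}(C)=0$, and $H^0(C)$ is free over $\mathbb F[h]$ with a nonzero element of quantum degree $2n$.

*Step 2: the complex $E$.* For $a,b\in\mathcal M_n$, let $D(a,b)$ be the diagram obtained by closing $F$ with the caps $a$ at the top and the cups $b$ at the bottom. The alternating orientation of $F$ extends to each $D(a,b)$. Let $R$ act by dots at the top ends of $F$.

If $a'\le a\le b\le b'$, the disk cobordisms on the caps and cups give an $R$-linear chain map

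$$C(D(a,b))\to C(D(a',b')).$$

By (4), these maps compose strictly. With simplicial signs, they define a double complex with columns

$$E^{k,\bullet}=\bigoplus_{a_0<\dots<a_k}C(D(a_0,a_k)).$$

Let $E$ be its total complex.

*Step 3: the homology of $E$.* Let $Fb$ denote $F$ with the cups $b$ attached. Rotating a ball containing the cups through a full turn shows that $Fb$ is isotopic to $b$ rel boundary. By (F1), we may choose bigraded homotopy equivalences $\varphi_b\colon Fb\to b$.

For $b\le b'$, the morphism $\varphi_{b'}\circ(F\delta_{bb'})\circ\varphi_b^{-1}$ has the same quantum degree as $\delta_{bb'}$. It therefore equals $\lambda(b,b')\delta_{bb'}$ for some $\lambda(b,b')\in\mathbb F$. This scalar is nonzero, because composing with $F$ is an equivalence of homotopy categories, with inverse given by $F^{-1}$.

By (4), $\lambda(o,b')=\lambda(b,b')\lambda(o,b)$. After replacing $\varphi_b$ by $\lambda(o,b)^{-1}\varphi_b$, we may therefore assume that all the scalars equal $1$.

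The maps $\varphi_b$ commute with the dots at the top and with cobordisms of the caps. So the homology of $D(a,b)$ is concentrated in degree zero, where it is identified $R$-linearly with $\operatorname{Hom}(a,b)$. For a chain $\gamma$ from $a$ to $b$, this module is $R_\gamma$, with $\delta_{ab}$ corresponding to $1$. By (4), the maps of Step 2 send $1$ to $1$, so they induce the quotient maps.

Thus taking the homology of the columns of $E$ gives exactly $N$. By Proposition 3, the homology of $E$ is concentrated in degree zero, and

$$H^0(E)=R\cdot(1,\dots,1)\cong R/I\quad\text{inside}\quad\bigoplus_aH^0(D(a,a)). \tag{6}$$

The element $(1,\dots,1)$ has quantum degree $n$ and spans that degree of $H^0(E)$.

*Step 4: a map $C\to E$.* The closing arcs of $L_n$ form an identity tangle with $4n$ ends. Replacing it by the tangle $X_{ab}$, consisting of the caps $a$ and the cups $b$, gives $D(a,b)$. The disk cobordism from the identity tangle to $X_{aa}$ consists of $n$ saddles. It gives an $R$-linear chain map

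$$\alpha_a\colon C\to C(D(a,a))$$

of quantum degree $-n$.

The distance from the identity tangle to $X_{ab}$ is $n+\rho(a,b)$. Also,

$$\rho(X_{aa},X_{ab})=\rho(X_{bb},X_{ab})=\rho(a,b).$$

By (4), for $a<b$ the two maps $C\to C(D(a,b))$, through $\alpha_a$ and through $\alpha_b$, are equal. So $\alpha=(\alpha_a)_a$ is an $R$-linear chain map $C\to E$.

*Step 5: $H^0(\alpha)$ is an isomorphism.* Let $\mathfrak o$ be a balanced orientation. Repeatedly pairing adjacent, oppositely oriented strands gives a matching $a$ compatible with $\mathfrak o$. The saddles of $\alpha_a$ then respect $\mathfrak o$.

For $w\in\{z,h-z\}$ we have $w^2=hw$ and $\Delta(w)=\pm w\otimes w$. So $\alpha_a(s_{\mathfrak o})$ is, up to sign and a power of $h$, a Lee cycle of $D(a,a)$. (This is the argument of [Ra].) By (F2), its class is nonzero after inverting $h$.

Distinct orientations give simultaneous eigenvectors of $z_1,\dots,z_{2n}$ with distinct systems of eigenvalues. Since $\alpha$ is $R$-linear, their images are linearly independent. So $H^0(\alpha)$ is injective after inverting $h$. As $H^0(C)$ is free, $H^0(\alpha)$ is injective.

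The element of quantum degree $2n$ found in Step 1 therefore maps to a nonzero multiple of $(1,\dots,1)$. By (6), $H^0(\alpha)$ is also onto.

Finally, let $\tau_{\le0}C\subset C$ be the canonical truncation. It is quasi-isomorphic to $H^0(C)\cong R/I$, and the composite $\tau_{\le0}C\to C\to E$ is a quasi-isomorphism. This gives the splitting. ∎

## 6. Twisted bands compute Tor

In this section we ignore quantum gradings and put the basepoint on $\ell_1$.

**Proposition 5.** *If $s\ge2n^2+4$ is even, then $I/\mathfrak mI$ is a direct summand of the $\mathbb F[h]$-module $\widetilde H^{-1}(K(n,s))$.*

*Proof.* *Step 1: the complex of a twisted band.* Let $z,z'$ be the dots on the left and right arcs of $e$, and let $S$ denote a saddle. The complex of $T^-$ is homotopy equivalent to

$$P_s=\Big(\mathbf 1\xrightarrow{S}e\xrightarrow{z-z'}e\xrightarrow{z+z'-h}\cdots\xrightarrow{z+z'-h}e\xrightarrow{z-z'}e\Big),$$

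in degrees $-s,\dots,0$. This is the standard two-strand calculation (compare [Kh1, Section 6.2]). Inductively, adding a crossing on the right, delooping and cancelling as in [BN2] replaces $z'$ by $h-z'$ in the existing maps. It also inserts a new map $z-z'$ after the saddle.

Let $P$ be the corresponding infinite complex in degrees $\le0$:

$$P=\Big(\cdots\xrightarrow{z-z'}e\xrightarrow{z+z'-h}e\xrightarrow{z-z'}e\Big).$$

Define $\theta\colon P\to P_s$ to be the identity in degrees greater than $-s$, the saddle in degree $-s$, and zero below. It is a chain map because $S^2=z+z'-h$ on $e$ and $S(z-z')=0$.

For complexes of tangles $X,Y$, let $\widetilde C[X,Y]$ be the reduced complex obtained by inserting $X$ in the odd bands and $Y$ in the even bands. By (F1),

$$\widetilde C(K(n,s))\simeq\widetilde C[P_sG,P_s].$$

Since $G$ is positive, its complex starts in degree zero with its oriented resolution. Projecting to that term and applying $\varepsilon$ to its closed circles gives a chain map $\psi\colon G\to\mathbf 1$. We obtain a commutative square

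$$\begin{array}{ccc}
\widetilde C[PG,P]&\xrightarrow{\ \theta\ }&\widetilde C[P_sG,P_s]\\[2pt]
\big\downarrow{\scriptstyle\psi}&&\big\downarrow{\scriptstyle\psi}\\[2pt]
\widetilde C[P,P]&\xrightarrow{\ \theta\ }&\widetilde C[P_s,P_s].
\end{array} \tag{7}$$

*Step 2: the bottom map is an isomorphism on $H^{-1}$.* The diagram $L_n$ has $2n^2$ positive crossings, and $P$ and $P_s$ lie in nonpositive degrees. A term in which some band has degree at most $-s$ therefore has total degree at most $2n^2-s\le-4$. So the bottom map is an isomorphism of chain groups in all degrees $\ge-3$.

*Step 3: the left map has a section.* Inserting $eG$ in band $i$ ties a local diagram $J$ into $\ell_{i+1}$. Here $J$ is obtained from $G$ by joining its two left ends and joining its two right ends. The effect on the complex is to tensor with $C(J)$ over $A$.

The diagram $J$ is positive and connected. Both closing arcs lie on the same Seifert circle. Regard $B=C^0(J)$, a tensor power of $A$, as an $A$-algebra through this circle. The induced map $\psi\colon B\to A$ applies $\varepsilon$ to all the other circles.

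The kernel of the multiplication $A\otimes A\to A$ is the annihilator of $z+z'-h$. Hence

$$H^0(J)=\operatorname{Ann}_B(\mathfrak b),$$

where $\mathfrak b$ is generated by the elements $z_\mu+z_\nu-h$ for the edges $\mu\nu$ of the Seifert graph. That graph is connected and bipartite, so $A\to B/\mathfrak b$ is an isomorphism.

The pairing $(x,y)\mapsto\psi(xy)$ on $B$ is perfect over $A$. It identifies $\operatorname{Ann}_B(\mathfrak b)$ with $\operatorname{Hom}_A(B/\mathfrak b,A)=A$. In other words, $\psi$ restricts to an isomorphism $H^0(J)\to A$.

Its inverse is a chain map $\iota\colon A\to C(J)$ with $\psi\iota=\mathrm{id}$. The map $\iota$ intertwines $z$ with the dot on either closing arc, since these two dots agree on $B$. It therefore commutes with the differentials coming from the copies of $P$. Applying $\iota$ at every odd band gives the section.

By Steps 2 and 3 and the square (7), $H^{-1}(\widetilde C[P,P])$ is a direct summand of $\widetilde H^{-1}(K(n,s))$.

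*Step 4: the homology of $\widetilde C[P,P]$.* Before reduction, this complex is $C\otimes_R\mathbf P$, where $\mathbf P$ is the tensor product over $R$, for $1\le i<2n$, of the complexes

$$\cdots\to R\xrightarrow{z_i+z_{i+1}-h}R\xrightarrow{z_i-z_{i+1}}R.$$

We have

$$A\otimes A=A[z']/\big((z'-z)(z'+z-h)\big),$$

and both factors are monic in $z'$. So the corresponding periodic complex over $A\otimes A$ is a free resolution of $A$. Adding one variable at a time shows that $\mathbf P$ is a free $R$-resolution of

$$R/(z_i-z_{i+1}:1\le i<2n)=A.$$

The complex $C\otimes_R\mathbf P$ is bounded above, and it is free over $A$ acting through $z_1$. Dividing by $z_1$ therefore computes a derived tensor product:

$$\widetilde C[P,P]\simeq(C\otimes_R^{\mathbf L}A)\otimes_A^{\mathbf L}\mathbb F[h]\simeq C\otimes_R^{\mathbf L}R/\mathfrak m.$$

By Theorem 4, its homology in degree $-1$ has the direct summand

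$$\operatorname{Tor}_1^R(R/I,R/\mathfrak m)=(I\cap\mathfrak m)/\mathfrak mI=I/\mathfrak mI.\qquad∎$$

## 7. The torsion of $I/\mathfrak mI$

In this section "degree" means polynomial degree, so $h$ and the $z_i$ have degree $1$.

Evaluating at $z_i=hv_i$, for all $v\in\{0,1\}^{2n}$, embeds $R$ in a product of copies of $\mathbb F[h]$. By (3),

$$g_j(v)=h^j\binom{w(v)}j,\qquad w(v)=\sum_{i\text{ odd}}v_i-\sum_{i\text{ even}}v_i\in\mathbb Z. \tag{8}$$

For $f\in R$, let $\hat f$ be the function on $\{0,1\}^n$ obtained by setting $h=1$ and setting all even-indexed $z_i$ to zero. If $f$ is homogeneous of degree $d$, then $\hat f$ is a multilinear polynomial of degree at most $d$. By (8), $\hat g_j(v)=\binom{|v|}j$, where $|v|$ is the number of ones in $v$.

**Lemma 6.** *If $n!$ is invertible in $\mathbb F$, then $I/\mathfrak mI\cong\mathbb F[h]/(h^n)$.*

*Proof.* By (8),

$$j!\,g_j=g_1(g_1-h)\cdots(g_1-(j-1)h).$$

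So $I$ is generated by $g_1=\sum_{i=1}^n(z_{2i-1}-z_{2i})$, and

$$I/\mathfrak mI\cong R/(\mathfrak m+\operatorname{Ann}g_1).$$

The element $\prod_i(z_{2i-1}+z_{2i}-h)$ annihilates $g_1$ and is congruent to $(-h)^n$ modulo $\mathfrak m$. Hence $h^n$ vanishes in this quotient.

Conversely, suppose that $f\in\operatorname{Ann}g_1$ is homogeneous of degree $d$ and that $f\equiv h^d\pmod{\mathfrak m}$. Then $\hat f(0)=1$, and $|v|\hat f(v)=0$ for all $v$. So $\hat f$ vanishes at every $v\ne0$. The unique multilinear polynomial with these values is $\prod_{i=1}^n(1-v_i)$. Hence $d\ge n$. ∎

**Lemma 7.** *Let $\operatorname{char}\mathbb F=p>0$, and let $m$ be a power of $p$ with $2m-1\le n$. Then $h^{m-1}g_m\notin\mathfrak mI$.*

*Proof.* Suppose that $h^{m-1}g_m=\sum_{j=1}^nf_jg_j$ with all $f_j\in\mathfrak m$ homogeneous. Then $\hat f_m$ has degree less than $m$ and no constant term.

For $j\ge1$ with $j\ne m$, we have $\binom mj=0$ in $\mathbb F$. Hence $\hat f_m(v)=1$ whenever $|v|=m$.

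Sum $\hat f_m(v)$ over all $v$ with $|v|=m$ that are supported in the first $2m-1$ coordinates. By Lucas's theorem, the sum is $\binom{2m-1}m=1$ in $\mathbb F$.

On the other hand, consider a monomial in $k$ of these coordinates, where $1\le k<m$. Its sum over the same set is

$$\binom{2m-1-k}{m-k}=\binom{m+(m-1-k)}{m-1}=0\quad\text{in }\mathbb F,$$

again by Lucas's theorem. Monomials involving any other coordinate also contribute zero. So the sum of $\hat f_m$ is $0$, a contradiction. ∎

## 8. Proofs of the theorems

*Proof of Theorem A.* Suppose $\operatorname{char}\mathbb F$ is zero or greater than $n$. By Proposition 5 and Lemma 6, $\mathbb F[h]/(h^n)$ is a summand of $\widetilde H^{-1}(K_n)$. Combining this with (2) and Lemma 1 gives

$$n\le\operatorname{ord}_{\mathbb F}(K_n)\le u(K_n)\le n,\qquad n\le\operatorname{ord}_{\mathbb F}(K_n)\le\operatorname{alt}(K_n)+1\le n.$$

This proves part 2, and taking $\mathbb F=\mathbb Q$ proves part 1.

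Over any field, $\widetilde H^{-1}(K_n)$ is a torsion module by (F2). Part 3 therefore follows from Proposition 5 and Lemma 7. ∎

*Proof of Theorem B.* If $d_r\ne0$ for a knot $K$, then $\operatorname{ord}_{\mathbb Q}(K)\ge2r-1$ by (1). By (2), $\operatorname{alt}(K)\ge2r-2$ and $u(K)\ge2r-1$.

Conversely, $K_{2r-1}$ has alternation number $2r-2$, unknotting number $2r-1$ and torsion order $2r-1$. By (1), it has $d_r\ne0$. ∎

*Proof of Theorem C.* By Theorem A, the numbers $\operatorname{ord}_{\mathbb F}(K_n)$ are unbounded for every field $\mathbb F$. Along an unknotting sequence for $K_n$, the torsion order changes by at most $1$ at each step, by (F4), and it ends at $0$. It therefore takes every value between $0$ and $\operatorname{ord}_{\mathbb F}(K_n)$. ∎

## References

* [Al] A. Alishahi, *Unknotting number and Khovanov homology*, Pacific J. Math. 301 (2019), 15–29.
* [AD] A. Alishahi and N. Dowlin, *The Lee spectral sequence, unknotting number, and the knight move conjecture*, Topology Appl. 254 (2019), 29–38.
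* [BN1] D. Bar-Natan, *Khovanov's homology for tangles and cobordisms*, Geom. Topol. 9 (2005), 1443–1499.
* [BN2] D. Bar-Natan, *Fast Khovanov homology computations*, J. Knot Theory Ramifications 16 (2007).
* [C+] C. Caprau, N. González, C. R. S. Lee, A. M. Lowrance, R. Sazdanović and M. Zhang, *On Khovanov homology and related invariants*, arXiv:2002.05247.
* [Kh1] M. Khovanov, *A categorification of the Jones polynomial*, Duke Math. J. 101 (2000), 359–426.
* [Kh2] M. Khovanov, *Crossingless matchings and the cohomology of $(n,n)$ Springer varieties*, Commun. Contemp. Math. 6 (2004), 561–577.
* [Kh3] M. Khovanov, *Link homology and Frobenius extensions*, Fund. Math. 190 (2006).
* [Kr] G. Kreweras, *Sur les partitions non croisées d'un cycle*, Discrete Math. 1 (1972).
* [Lee] E. S. Lee, *An endomorphism of the Khovanov invariant*, Adv. Math. 197 (2005), 554–586.
* [LMZ] L. Lewark, L. Marino and C. Zibrowius, *Khovanov homology and refined bounds for Gordian distances*, arXiv:2409.05743.
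* [MTV] M. Mackaay, P. Turner and P. Vaz, *A remark on Rasmussen's invariant of knots*, J. Knot Theory Ramifications 16 (2007).
* [MM] C. Manolescu and M. Marengon, *The Knight Move Conjecture is false*, Proc. Amer. Math. Soc. 148 (2020); arXiv:1809.09769.
* [MO] C. Manolescu and P. Ozsváth, *On the Khovanov and knot Floer homologies of quasi-alternating links*, Proc. Gökova Geometry-Topology Conference 2007, 60–81.
* [Pr] J. H. Przytycki, *When the theories meet: Khovanov homology as Hochschild homology of links*, Quantum Topol. 1 (2010).
* [Ra] J. Rasmussen, *Khovanov homology and the slice genus*, Invent. Math. 182 (2010), 419–447.
* [Ro] L. Rozansky, *A categorification of the stable $SU(2)$ Witten–Reshetikhin–Turaev invariant of links in $S^2\times S^1$*, arXiv:1011.1958.
* [Sc] D. Schütz, *A note on the $X$-torsion order of a knot*, Canad. Math. Bull. (2025); arXiv:2412.05156.
* [St] M. Stošić, *Khovanov homology of torus links*, Topology Appl. 156 (2009); arXiv:math/0606656.
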